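\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{observation}{Observation}[section]
\newtheorem{definition}{Definition}[section]
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\mr}{minrk}
\DeclareMathOperator{\im}{im}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{^{\mathsf T}}

\title{Constructing Graphs and Networks with Irrational and Transcendental Linear Coding Rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The fractional minrank of a graph is the best rate of a linear index code with that graph as side information. It is also known as the fractional Haemers bound on the Shannon capacity. It is defined as an infimum of rational numbers, and it has been open whether it, or more generally the linear coding capacity of a network, must be rational. We show that it need not be. Up to an integer summand, every real algebraic number is the fractional minrank of a finite undirected graph, and so is an explicit transcendental number. One graph serves for all fields. It follows that some multiple-unicast network has transcendental linear coding capacity. The proof imposes linear recurrences on the barcode of a nilpotent matrix by finitely many matrix equations. It then turns these equations into a graph without changing the optimal value.
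\end{abstract}

\section{Introduction}

The minrank of a graph is the least rank of a matrix with ones on the diagonal and zeros at all pairs of distinct non-adjacent vertices. Haemers~\cite{Hae81} introduced it as an upper bound on the Shannon capacity. Bar-Yossef, Birk, Jayram, and Kol~\cite{BBJK11} showed that it is also the length of a shortest scalar linear \emph{index code}. In that problem a sender holds one message for each vertex. The receiver at a vertex wants its own message and already knows the messages of its neighbors.

Codes improve when messages are vectors~\cite{AHLSW08}. The entries of the matrix then become $n\times n$ blocks, and the rank is divided by $n$. The infimum over $n$ is the \emph{fractional minrank} (Definition~\ref{def:minrank}). For the $5$-cycle, for instance, the minrank is $3$, and blocks of size two give the optimal value $5/2$. Blasiak~\cite{Bla13} and Bukh and Cox~\cite{BC19} studied this parameter as the \emph{fractional Haemers bound}. Grossmann and Woerdeman~\cite{GW} introduced it for general partial matrices under the name \emph{fractional minimal rank}.

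The definition does not tell us whether the infimum is attained, or even whether it is rational. The same issue arises for networks. Cannons, Dougherty, Freiling, and Zeger~\cite{CDFZ06} proved in 2006 that the routing capacity of a network is rational. They left open whether the linear coding capacity and the general coding capacity are rational. Dougherty, Freiling, and Zeger showed that these two capacities can differ~\cite{DFZ05}, and that the general capacity need not be achieved~\cite{DFZ06}. More recently, Li~\cite{Li23} proved that solvability of networks is undecidable. Closest to our work, K\"uhne and Yashfe~\cite{KY22} encoded approximate matrix equations in matroids and proved that almost multilinear representability is undecidable. These results concern whether a prescribed rational value can be reached or approached. To our knowledge, no irrational linear capacity or fractional minrank was known.

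Here we settle the rationality question for linear codes. For every real algebraic number $\alpha$, and also for the transcendental number
\begin{equation}\label{eq:xi}
\xi=\sum_{j\ge 0}2^{-2^j-2j-2}=0.141616\ldots,
\end{equation}
we construct an undirected graph whose fractional minrank over every field is that number plus an integer (Theorem~\ref{thm:main}). In particular, the infimum that defines the fractional Haemers bound is not always attained.

Two consequences follow. First, the linear coding capacity of a network can be transcendental (Corollary~\ref{cor:network}). Second, the closed cone of rank functions of a fixed number of subspaces cannot always be described by finitely many polynomial inequalities with algebraic coefficients (Corollary~\ref{cor:cone}). Our results do not address nonlinear codes.

Several ingredients are classical. Encoding arithmetic by incidences goes back to von Staudt. Peeters~\cite{Pee96} encoded field arithmetic in the minrank of graphs, and a version of von Staudt's construction that tolerates errors of small rank is used in~\cite{KY22}. Our invertibility gadget is the eight-vertex graph of Kochen and Specker~\cite{KS67}. Summing dimension inequalities with geometric weights is the method of Golod and Shafarevich~\cite{GS64}. Irrational normalized ranks are also known from the work of Austin~\cite{Aus13} and Grabowski~\cite{Gra14} on the Atiyah problem. There the rank is evaluated in one fixed representation, whereas we must bound it in all approximate representations.

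\section{Background and overview}

\subsection{Fractional minrank and linear codes}

All graphs are finite, simple, undirected, and non-empty. Let $\F$ be a field. We call two distinct non-adjacent vertices $u,v$ \emph{orthogonal} and write $u\perp v$.

\begin{definition}[Fractional minrank]\label{def:minrank}
Let $G$ be a graph with vertex set $V$. A matrix $M=[M_{uv}]_{u,v\in V}$ with blocks in $\F^{n\times n}$ \emph{fits} $G$ if $M_{vv}=I$ for all $v$, and $M_{uv}=0$ whenever $u\perp v$. Let $\mr_n(G)$ be the least rank of such a matrix. The \emph{fractional minrank} of $G$ is
\[
\lambda_\F(G)=\inf_{n\ge1}\frac{\mr_n(G)}{n}.
\]
\end{definition}

The matrix $M$ is not required to be symmetric. We write $M[R,C]$ for the submatrix with block rows $R$ and block columns $C$.

\begin{definition}[Linear index code]
Let $x=(x_v)_{v\in V}$ with $x_v\in\F^n$. A \emph{linear index code} of length $\ell$ is a linear map $x\mapsto Bx\in\F^\ell$ such that each $x_v$ is a linear function of $Bx$ and of the $x_u$ with $u$ adjacent to $v$.
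\end{definition}

The decoding condition says exactly that $DB$ fits $G$ for some matrix $D$. So the shortest code has length $\mr_n(G)$, as in~\cite{BBJK11}. A matrix that fits a disjoint union is block diagonal, which gives the following.

\begin{observation}\label{obs:union}
The disjoint union of $k$ copies of $G$ has fractional minrank $k\lambda_\F(G)$.
\end{observation}

\subsection{Overview of the construction}

\textbf{From recurrences to equations.} The ranks $r_t=\rk Z^t$ of the powers of a nilpotent matrix carry the same information as its barcode. Two matrix equations suffice to impose a linear inequality between shifts and dilations of this sequence, for all $t$ at once. If the equations hold only up to rank $\eps$, then the $t$-th inequality holds up to $O((t+1)\eps)$. We choose inequalities that bound $r_1$ from below when they are summed with rapidly decreasing weights. The total error is then $O(\eps)$.

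\textbf{From equations to a graph.} The graph contains an independent set of some size $r$. After its diagonal blocks are used as pivots, a fitting matrix leaves a Schur complement of some rank $\delta$, and its total rank is $rn+\delta$. One part of the graph, the \emph{core}, expresses the equations. A second part, a \emph{ladder} of length $N$, forces $r_1\le N\delta$.

\textbf{Keeping the exact value.} The main difficulty is that the same excess $\delta$ could be used both on the ladder and to violate the equations. We prevent this with two ladders, placed so that every vertex of the core is orthogonal to one of them. The relevant submatrices of the Schur complement are then block triangular. Rank that is used on both ladders is therefore not available to the core.

\subsubsection*{Example}
Let $\rho=(3-\sqrt5)/2$, so that $\rho^2-3\rho+1=0$. Suppose that the powers of an $n\times n$ matrix satisfy $3r_{t+1}-r_t-r_{t+2}\ge0$ for all $t\ge0$. Multiply by $\rho^{t+1}$ and sum over $t$. All terms cancel except $r_1-\rho r_0$, so $r_1\ge\rho n$. On the other hand, the sequence $\rho^t n$ satisfies every inequality with equality, and it is approximated by the ranks of the powers of large nilpotent matrices. Our construction turns this example into a graph with fractional minrank $r+\rho/N$.

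\section{Algebraic formulation}\label{sec:algebra}

\paragraph{Approximate equality}
Given an error parameter $\eps\ge0$, we write $X\approx Y$ if $\rk(X-Y)=O(\eps)$. Implied constants depend only on the system of equations under discussion. They never depend on the field, the block size $n$, or the ladder length $N$. The relation $\approx$ is preserved by sums and by multiplication with arbitrary matrices.

A square matrix $X$ is \emph{nearly invertible} if its corank is $O(\eps)$. This holds if and only if $YX\approx I$ for some $Y$, and if and only if $X\approx X'$ for some invertible $X'$. For square matrices, $XY\approx I$ implies $YX\approx I$, because $I-XY$ and $I-YX$ have the same rank.

\paragraph{Systems and their values}
A \emph{system} $\Sigma$ is a finite list of polynomial equations with integer coefficients in noncommuting variables $x_1,\dots,x_m$. An \emph{assignment} of size $n$ is a tuple $X_1,\dots,X_m\in\F^{n\times n}$. Its \emph{defect} is the largest rank of the difference between the two sides of an equation. An equation between block matrices is read block by block, which changes defects by at most a constant factor.

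\begin{definition}[Value of a system]\label{def:value}
A system has \emph{value} $\mu$ if the following hold over every field.
\begin{itemize}
\item[(V1)] Every assignment of size $n$ and defect at most $\eps$ satisfies $\rk X_1\ge\mu n-O(\eps)$.
\item[(V2)] There are assignments of sizes $n\to\infty$ with defect $o(n)$ and $\rk X_1\le\mu n+o(n)$.
\end{itemize}
\end{definition}

A system is \emph{elementary} if each of its equations has one of the forms
\[
x_k=1,\qquad x_k=x_i+x_j,\qquad x_k=x_ix_j\qquad(i,j,k\text{ distinct}).
\]

\begin{observation}\label{obs:elementary}
If some system has value $\mu$, then some elementary system has value $\mu$.
\end{observation}
\begin{proof}
Move terms and add $1$ to both sides, so that both sides of every equation are non-zero polynomials with non-negative coefficients. Compute each side by additions and multiplications, with a new variable for each step. An equality $x_k=x_i$ can be written as $x_k=x_ix_j$ with a new variable $x_j=1$. Use this to copy repeated operands and to equate the two sides.

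In an assignment of defect $\eps$ for the new system, every new variable agrees up to rank $O(\eps)$ with the polynomial that it stands for. This gives (V1). Extending an old assignment by the exact values of these polynomials does not increase the defect. This gives (V2).
\end{proof}

\paragraph{Barcodes and profiles}
A vector space with a nilpotent operator $Z$ is a direct sum of Jordan blocks. As in persistence~\cite{ZC05}, we view it as a module over a polynomial ring and call the blocks \emph{bars}. For a sequence $f$ and $l\ge1$, put $\Delta f(l)=f(l-1)-2f(l)+f(l+1)$. If $f(t)=\rk Z^t$, then there are exactly $\Delta f(l)$ bars of length $l$.

A real sequence $f$ is \emph{convex} if $\Delta f\ge0$. If $f$ is convex and tends to $0$, then summing twice gives
\begin{equation}\label{eq:bars}
f(t)=\sum_{l>t}(l-t)\,\Delta f(l)\qquad(t\ge0).
\end{equation}
A \emph{profile} is a convex sequence that tends to $0$ and has $f(0)=1$.

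\begin{observation}\label{obs:profile}
For every profile $f$ and every field there are nilpotent $n\times n$ matrices $Z^{(n)}$ such that $\rk (Z^{(n)})^t/n\to f(t)$ for each $t\ge0$.
\end{observation}
\begin{proof}
Take $\lfloor n\Delta f(l)\rfloor$ bars of length $l$ for each $l$. By~\eqref{eq:bars} their total length is at most $n$. Fill the remaining dimensions with bars of length one. The limit follows from~\eqref{eq:bars} by dominated convergence.
\end{proof}

\section{Rank programs}\label{sec:programs}

We now produce systems with prescribed values.

\begin{definition}[Rank program]
Let $f_1,\dots,f_k$ be unknown sequences. A \emph{term} is an expression $f_a(dt+s)$ with integers $d\ge1$ and $s\ge0$. A \emph{constraint} states that one non-empty finite sum of terms is at least another such sum, for all integers $t\ge0$. Terms may be repeated. A \emph{rank program} is a finite list of constraints.
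\end{definition}

\begin{prop}\label{prop:program}
For every rank program there is a system, whose first $k$ variables are assigned matrices $Z_1,\dots,Z_k$, with the following properties over every field.
\begin{itemize}
\item[(i)] In an assignment of defect at most $\eps$, the sequences $t\mapsto\rk Z_a^t$ violate the $t$-th instance of each constraint by at most $(t+1)e$. Here $e=O(\eps)$ does not depend on $t$.
\item[(ii)] Let $f_1,\dots,f_k$ be profiles that satisfy all constraints with equality. Then there are assignments of sizes $n\to\infty$ and defect $o(n)$ with $\rk Z_a^t/n\to f_a(t)$ for all $a$ and $t$.
\end{itemize}
\end{prop}
\begin{proof}
Fix a constraint. Form the block diagonal matrices $A=\bigoplus Z_a^d$ and $C=\bigoplus Z_a^s$, with one block for each term $f_a(dt+s)$ on the larger side. Define $A'$ and $C'$ in the same way from the smaller side. The constraint then reads $\rk A^tC\ge\rk (A')^tC'$. Introduce block matrices $P,Q$ of new variables, and the equations
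\begin{equation}\label{eq:dominate}
(A'P-PA)\,C=0,\qquad PCQ=C'.
\end{equation}
The system consists of these equations for all constraints.

(i) Both equations hold up to some rank $e=O(\eps)$. Since $A$ and $C$ commute,
\[
(A')^tPC-PA^tC=\sum_{l=0}^{t-1}(A')^{t-1-l}\,(A'P-PA)\,C\,A^l .
\]
This matrix has rank at most $te$. Hence $(A')^tC'$ differs from $PA^tCQ$ by rank at most $(t+1)e$, which proves the claim.

(ii) Choose the $Z_a$ by Observation~\ref{obs:profile}. Consider the modules $Y=\im C$ and $Y'=\im C'$, with the nilpotent operators $A$ and $A'$. The ranks of the $t$-th powers of these two operators, divided by $n$, have the same limit $h(t)$. The sequence $h$ is convex and tends to $0$. For each fixed $l$, both modules have $n\Delta h(l)+o(n)$ bars of length $l$. By~\eqref{eq:bars}, the sum $\sum_{l\le L}l\,\Delta h(l)$ tends to $h(0)=\lim\dim Y'/n$ as $L\to\infty$. Matching bars of equal length therefore gives isomorphic direct summands $Y_0\subseteq Y$ and $Y_0'\subseteq Y'$ with $\dim Y'/Y_0'=o(n)$.

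Let $P$ be a linear extension of the module map $Y\to Y_0\cong Y_0'$. The first equation in~\eqref{eq:dominate} holds exactly. Let $\pi$ be a projection of $Y'$ onto $Y_0'$. Since $\im PC=Y_0'$, we can choose $Q$ with $PCQ=\pi C'$. The second equation then holds up to rank $o(n)$.
\end{proof}

\subsection{Algebraic values}

A \emph{Pisot number} is a real algebraic integer $\theta>1$ whose other conjugates have modulus less than $1$. We use Pisot's theorem that every real number field is generated over $\mathbb Q$ by a Pisot number; see~\cite[Chapter~I]{Sal63}.

\begin{prop}\label{prop:algebraic}
Every algebraic number $\mu\in(0,1/2]$ is the value of a system.
\end{prop}
\begin{proof}
Let $\theta$ be a Pisot number that generates $\mathbb Q(\mu)$. Let $\theta_2,\dots,\theta_d$ be its other conjugates, and put $\rho=1/\theta$. Write
\[
(1-\theta S)\prod_{j=2}^d(1-\theta_jS)=\sum_{i=0}^da_iS^i,
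\qquad
L\mu=\sum_{i=0}^{d-1}c_i\rho^i,
\]
with integers $a_i,c_i$ and $L\ge1$. Consider the conditions
\begin{equation}\label{eq:algprogram}
\sum_{i=0}^d a_i f_2(t+i)=0,\qquad L f_1(t+1)=\sum_{i=0}^{d-1}c_if_2(t+i).
\end{equation}
After the negative terms are moved to the other side, each condition is a pair of constraints. Apply Proposition~\ref{prop:program} to this rank program.

Put $f_2(t)=\rho^t$, $f_1(0)=1$, and $f_1(t+1)=\mu\rho^t$. These are profiles, because $\mu\le1/2$, and they satisfy~\eqref{eq:algprogram}. Since $f_1(1)=\mu$, part (ii) of the proposition gives (V2).

For (V1), take an assignment of defect at most $\eps$ and put $R_t=\rk Z_2^t$. Let $S$ act on sequences by $(SR)_t=R_{t+1}$, and put $y=\sum_ia_iS^iR$. By part (i), $|y_t|\le(t+1)e$. The coefficients of the power series $\prod_{j\ge2}(1-\theta_jS)^{-1}=\sum_l\gamma_lS^l$ decrease exponentially. Since $R$ is bounded, we may apply this series to $y$ and obtain
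\[
|R_t-\theta R_{t+1}|=\Big|\sum_{l\ge0}\gamma_l\,y_{t+l}\Big|\le e\sum_{l\ge0}|\gamma_l|\,(t+l+1).
\]
For $t<d$ the right side is $O(\eps)$. As $R_0=n$, it follows that $|R_i-\rho^in|=O(\eps)$ for $i<d$. The second condition in~\eqref{eq:algprogram}, at $t=0$, now gives $\rk Z_1\ge\mu n-O(\eps)$.
\end{proof}

\subsection{A transcendental value}

We use the following case of Ridout's theorem~\cite{Rid57}. If $\alpha$ is real algebraic and $\eta>0$, then only finitely many pairs of integers $a$ and $k\ge1$ satisfy $0<|\alpha-a/2^k|<2^{-(1+\eta)k}$.

\begin{prop}\label{prop:transcendental}
The number $\xi$ in~\eqref{eq:xi} is transcendental and is the value of a system.
\end{prop}
\begin{proof}
Put $k_j=2^j+2j+2$. The partial sum of~\eqref{eq:xi} up to index $j$ has denominator $2^{k_j}$. Its distance from $\xi$ is positive and at most $2\cdot2^{-k_{j+1}}$. Since $k_{j+1}/k_j\to2$, Ridout's theorem with $\eta=1/2$ shows that $\xi$ is transcendental.

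Apply Proposition~\ref{prop:program} to the rank program
\[
2f_2(t+1)\ge f_2(t),\qquad 4f_1(t+1)\ge f_2(t+1)+f_1(2t+2).
\]
Put $f_2(t)=2^{-t}$, $f_1(0)=1$, and $f_1(t)=\sum_{j\ge0}4^{-j-1}2^{-2^jt}$ for $t\ge1$. The last formula defines a convex sequence whose value at $t=0$ would be $1/3$, and raising the initial value preserves convexity. So $f_1$ and $f_2$ are profiles. They satisfy both constraints with equality, and $f_1(1)=\xi$. This gives (V2).

For (V1), put $R_t=\rk Z_1^t$ and $R'_t=\rk Z_2^t$. We have $R'_0=n$ and $2R'_{t+1}\ge R'_t-(t+1)e$. By induction, $R'_t\ge2^{-t}n-te$. For $t\ge1$ the second constraint then gives
\[
4R_t-R_{2t}\ge R'_t-te\ge2^{-t}n-2te.
\]
Take $t=2^j$, multiply by $4^{-j-1}$, and sum over $j\ge0$. The left sides telescope to $R_1$, because $R$ is bounded. We obtain $R_1\ge\xi n-e$.
\end{proof}

\section{The graph of a system}\label{sec:graph}

Fix an elementary system $\Sigma$ in $x_1,\dots,x_m$ with value $\mu$, and an integer $N\ge2$. We define a graph $G_N$ by listing its orthogonal pairs. All other pairs of distinct vertices are adjacent.

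\textbf{Frame.} The \emph{frame} $\Phi$ is a set of pairwise orthogonal vertices, which we also call coordinates. It consists of $0,1,\dots,m$, of four coordinates $\sigma_1,\tau_1,\sigma_2,\tau_2$, and of one \emph{spare} coordinate for each link defined below. Put $r=|\Phi|$. Every vertex $v\notin\Phi$ has a \emph{support} $S(v)\subseteq\Phi$ and is orthogonal to all coordinates outside $S(v)$.

\textbf{Links.} Certain vertices are called \emph{points}. A \emph{link} $[i\to j;\,s,s']$ is a new vertex $v$ with support $\{i,j\}$ that is orthogonal to the points $s$ and $s'$. A link may also list just one point. Each link comes with its own spare coordinate $l$ and six \emph{guard} vertices. The guards $a_1,a_2$ have support $\{j,l\}$, and the guards $b_1,b_2,c_1,c_2$ have support $\{i,j,l\}$. We declare, for $\nu=1,2$,
\[
a_\nu\perp b_\nu,\qquad a_\nu\perp c_\nu,\qquad b_\nu\perp c_\nu,\qquad b_\nu\perp v,\qquad c_1\perp c_2 .
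\]

\textbf{Core.} The \emph{core} consists of the following vertices, together with the guards of all links.
\begin{itemize}
\item[(C1)] Two points $o,p$ with support $\{0,\dots,m\}$, and the links $[i\to0;\,o]$ for $1\le i\le m$.
\item[(C2)] For an equation $x_k=1$, the link $[0\to k;\,o,p]$.
\item[(C3)] For an equation $x_k=x_i+x_j$, two points $q,q'$ with supports $\{0,i,k\}$ and $\{0,j,k\}$, the links
\[
[0\to i;\,o,q],\quad[0\to k;\,o,q],\quad[0\to j;\,o,q'],\quad[0\to k;\,o,q'],
\]
and an \emph{adder}. This is a vertex with support $\{i,j,k\}$ that is orthogonal to $q$, $q'$, and $p$.
\item[(C4)] For an equation $x_k=x_ix_j$, a point $q$ with support $\{0,i,j,k\}$ and the links
\[
[0\to i;\,p,q],\quad[0\to j;\,o,q],\quad[i\to k;\,o,q],\quad[j\to k;\,q,p].
\]
\item[(C5)] For $h=1,2$, a point $z_h$ with support $\{0,1,\sigma_h,\tau_h\}$ and the links $[0\to1;\,p,z_h]$ and $[\tau_h\to1;\,z_h]$.
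\item[(C6)] For every point $s$ above and every $i\in S(s)\setminus\{0\}$, the link $[0\to i;\,s]$.
\end{itemize}

\textbf{Ladders.} For $h=1,2$, the \emph{ladder} $L_h$ consists of new vertices $\kappa_1,\dots,\kappa_N$ and $\pi_1,\dots,\pi_{N-1}$, all with support $\{\sigma_h,\tau_h\}$. We omit $h$ from their names. With $\pi_0=\sigma_h$ and $\pi_N=z_h$, we declare $\kappa_t\perp\pi_{t-1}$ and $\kappa_t\perp\pi_t$ for $1\le t\le N$. Finally, every core vertex whose support misses $\{\sigma_h,\tau_h\}$ is orthogonal to all vertices of $L_h$.

\begin{observation}\label{obs:miss}
The frame and the core do not depend on $N$. The support of every core vertex misses $\{\sigma_1,\tau_1\}$ or $\{\sigma_2,\tau_2\}$.
\end{observation}

\subsection{Lower bound}

Let $M$ fit $G_N$ with block size $n$. For $v\notin\Phi$, put $u_v=M[v,\Phi]$ and $w_v=M[\Phi,v]$. The blocks of $u_v$ and $w_v$ vanish outside $S(v)$. For a point $s$ we write $s[i]=M_{is}$. Since $M[\Phi,\Phi]=I$, the Schur complement $E$ of this submatrix has blocks
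\[
E_{vv'}=M_{vv'}-u_vw_{v'}\qquad(v,v'\notin\Phi).
\]
Put
\[
\delta=\rk E=\rk M-rn,\qquad \delta_h=\rk E[L_h,L_h],\qquad \eps=\delta-\min(\delta_1,\delta_2).
\]
In this subsection $\approx$ refers to this $\eps$.

\begin{prop}\label{prop:triangular}
For all core vertices $v,v'$ we have $\rk E_{vv'}\le\eps$. In particular $u_vw_v\approx I$, and $u_vw_{v'}\approx0$ if $v\perp v'$.
\end{prop}
\begin{proof}
By Observation~\ref{obs:miss}, $S(v)$ misses $\{\sigma_h,\tau_h\}$ for some $h$. For $y\in L_h$ we have $M_{vy}=0$ because $v\perp y$, and $u_vw_y=0$ because the supports are disjoint. Thus $E[v,L_h]=0$. The submatrix of $E$ with rows $\{v\}\cup L_h$ and columns $\{v'\}\cup L_h$ is block triangular. Hence $\rk E_{vv'}+\delta_h\le\delta$.
\end{proof}

\begin{prop}\label{prop:link}
For every link $[i\to j;\,\dots]$ there is a matrix $Y$ such that $s[j]\approx Ys[i]$ for each point $s$ listed in the link.
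\end{prop}
\begin{proof}
Let $v$ be the link and $l$ its spare coordinate. We first show that $M_{vj}$ is nearly invertible. For this we restrict the rows and columns of $v$ and of its guards to the coordinates $i,j,l$.

Stack the rows $u_{a_\nu},u_{b_\nu},u_{c_\nu}$ into one $3n\times3n$ matrix, and place the three corresponding columns in another. By Proposition~\ref{prop:triangular} the product of these matrices is approximately $I$. So is their product in the other order, that is,
\[
w_{a_\nu}u_{a_\nu}+w_{b_\nu}u_{b_\nu}+w_{c_\nu}u_{c_\nu}\approx I\qquad(\nu=1,2).
\]
Let the rows of a matrix $K$ span the left kernel of $M_{vj}$, and put $g=Ku_v$. Only the $i$-th block of $g$ can be non-zero, so $gw_{a_\nu}=0$. Also $gw_{b_\nu}\approx0$, since $v\perp b_\nu$. Therefore $g\approx gw_{c_\nu}u_{c_\nu}$ for both $\nu$. As $c_1\perp c_2$, we get
\[
g\approx g\,w_{c_1}u_{c_1}\approx g\,w_{c_2}(u_{c_2}w_{c_1})u_{c_1}\approx0 .
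\]
It follows that $K\approx Ku_vw_v=gw_v\approx0$. Thus $M_{vj}$ is nearly invertible.

Choose $H$ with $HM_{vj}\approx I$. Each listed point $s$ satisfies $M_{vi}s[i]+M_{vj}s[j]=u_vw_s\approx0$. So $Y=-HM_{vi}$ has the required property.
\end{proof}

\begin{prop}\label{prop:core}
For $h=1,2$ we have $\rk z_h[\tau_h]\ge\mu n-O(\eps)$.
\end{prop}
\begin{proof}
We may conjugate $M$ by any invertible block diagonal matrix. The result still fits $G_N$, and the numbers $\delta$, $\delta_h$, and $\rk z_h[\tau_h]$ do not change.

Let $s$ be a point. By (C6) and Proposition~\ref{prop:link}, each block of $w_s$ is approximately a left multiple of $s[0]$. Since $u_sw_s\approx I$, the block $s[0]$ is nearly invertible. After conjugating at the points, we may assume that $s[0]\approx I$ for every point $s$. The links in (C1) now show that $o[1],\dots,o[m]$ are nearly invertible. After conjugating at the coordinates $1,\dots,m$, we may also assume that $o[i]\approx I$ for $0\le i\le m$.

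With this normalization, a link $[0\to i;\,s,s']$ gives $s[i]\approx s'[i]$. Put $X_i=p[i]$. We claim that this assignment has defect $O(\eps)$.
\begin{itemize}
\item In (C2) we get $X_k\approx o[k]\approx I$.
\item In (C3) the links show that $q[i]$, $q[k]$, $q'[j]$, and $q'[k]$ are all approximately $I$. Moreover $q[j]=q'[i]=0$. Let $v$ be the adder. From $v\perp q$ and $v\perp q'$ we get $M_{vi}\approx M_{vj}\approx-M_{vk}$. Since $u_vw_v\approx I$, the block $M_{vk}$ is nearly invertible. From $v\perp p$ we get $M_{vk}(X_k-X_i-X_j)\approx0$, and hence $X_k\approx X_i+X_j$.
\item In (C4) the first three links give $q[i]\approx X_i$, $q[j]\approx I$, and $q[k]\approx q[i]$. So the matrix $Y$ of the fourth link satisfies $Y\approx Yq[j]\approx q[k]\approx X_i$. Therefore $X_k\approx YX_j\approx X_iX_j$.
\end{itemize}
By (V1), $\rk X_1\ge\mu n-O(\eps)$. By (C5), $X_1\approx z_h[1]\approx Y'z_h[\tau_h]$ for some matrix $Y'$. The proposition follows.
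\end{proof}

\begin{prop}\label{prop:ladder}
For $h=1,2$ we have $\rk z_h[\tau_h]\le(N-1)\delta_h+\delta$.
\end{prop}
\begin{proof}
Put $R=\{\sigma_h,\tau_h\}\cup L_h$. All vertices of $L_h$ have support $\{\sigma_h,\tau_h\}$. Eliminating these two coordinates therefore gives
\[
\rk M[R,R]=2n+\delta_h,\qquad
\rk M[R,R\cup\{z_h\}]=2n+\rk E[L_h,L_h\cup\{z_h\}]\le2n+\delta .
\]
For $0\le t\le N$, let $W_t$ be the column space of $M[R,\pi_t]$. If $t<N$ then $\pi_t\in R$, and the identity block on the diagonal shows that $\dim W_t=n$.

The projection onto block row $\kappa_t$ maps the column space of $M[R,R]$ onto $\F^n$, and it vanishes on $W_{t-1}+W_t$. Hence $\dim(W_{t-1}+W_t)\le n+\delta_h$ for $t<N$. In the same way, $\dim(W_{N-1}+W_N)\le n+\delta$. Adding the spaces one at a time gives
\[
\dim(W_0+\dots+W_N)\le n+(N-1)\delta_h+\delta .
\]
The left side is at least the rank of
\[
M[\{\sigma_h,\tau_h\},\{\sigma_h,z_h\}]=\begin{pmatrix}I&z_h[\sigma_h]\\0&z_h[\tau_h]\end{pmatrix},
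\]
which is $n+\rk z_h[\tau_h]$.
\end{proof}

\begin{prop}\label{prop:lower}
There is an $N_0$, depending only on $\Sigma$, such that $\lambda_\F(G_N)\ge r+\mu/N$ for all $N\ge N_0$ and all fields $\F$.
\end{prop}
\begin{proof}
Choose $h$ with $\delta_h=\delta-\eps$. By Propositions~\ref{prop:core} and~\ref{prop:ladder}, there is a constant $C$ that depends only on $\Sigma$ such that
\[
\mu n-C\eps\le(N-1)\delta_h+\delta=N\delta-(N-1)\eps .
\]
If $N\ge C+1$, then $\delta\ge\mu n/N$. So every fitting matrix has rank at least $(r+\mu/N)n$.
\end{proof}

\subsection{Upper bound}

We obtain fitting matrices from subspaces of a space with a symmetric bilinear form $D$. A subspace with basis matrix $B$ is \emph{nondegenerate} if its Gram matrix $B\tr DB$ is invertible. Suppose that each vertex $v$ is given a nondegenerate subspace of dimension $n$, with basis matrix $B_v$. Then
\begin{equation}\label{eq:gram}
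M_{uv}=(B_u\tr DB_u)^{-1}B_u\tr DB_v
\end{equation}
defines a matrix whose rank is at most the dimension of the space. Its diagonal blocks are $I$, and $M_{uv}=0$ whenever the two subspaces are orthogonal. Below, a tuple of matrices denotes a block column, and also the subspace spanned by that column.

We first show that guards can always be placed.

\begin{prop}\label{prop:guard}
Let $\F$ be algebraically closed, let $D_i,D_j\in\F^{n\times n}$ be symmetric and invertible, and give $\F^{3n}$ the form $D_i\oplus D_j\oplus D_j$. Let $v=(X,I,0)$ with $X$ arbitrary. Then there are nondegenerate subspaces $a_\nu,b_\nu,c_\nu$ $(\nu=1,2)$ of dimension $n$ that satisfy all orthogonality relations required of the guards of $v$, and such that $a_1,a_2$ vanish in the first block.
\end{prop}
\begin{proof}
Put $A=D_j^{-1}X\tr D_iX$. Every element $y$ of the commutative algebra $\F[A]$ satisfies $y\tr D_j=D_jy$. We claim that there are $y_1,y_2\in\F[A]$ with
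\begin{equation}\label{eq:guard}
A(1+y_1^2)(1+y_2^2)+1+y_1y_2=0
\end{equation}
such that $1+y_\nu^2$ and $1+A(1+y_\nu^2)$ are invertible for $\nu=1,2$.

Choose a scalar $y_1\ne0$ with $1+y_1^2\ne0$. For each eigenvalue $s$ of $A$, put $t=s(1+y_1^2)$ and require also that
\[
1+t\ne0,\qquad y_1^2-4t(1+t)\ne0 .
\]
Both expressions are non-zero polynomials in $y_1$. Indeed, the second is $y_1^2$ if $4s=0$ and has degree four otherwise. So such a scalar exists.

The algebra $\F[A]$ is a product of local Artinian algebras, one for each eigenvalue $s$. In the residue field at $s$, equation~\eqref{eq:guard} becomes $ty_2^2+y_1y_2+1+t=0$. It has a simple root $\bar y$, by the choice of $y_1$. By Hensel's lemma these roots lift to a solution $y_2\in\F[A]$. It remains to check invertibility for $\nu=2$ in each residue field. If $1+\bar y^2=0$, then~\eqref{eq:guard} gives $y_1\bar y=-1$, and so $y_1^2=-1$. If $1+s(1+\bar y^2)=0$, then~\eqref{eq:guard} gives $\bar y=y_1$, and so $1+t=0$. Both cases were excluded, which proves the claim.

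Put $e_\nu=(1+y_\nu^2)^{-1}$, and define
\[
a_\nu=(0,\,-y_\nu,\,I),\qquad c_\nu=(X,\,e_\nu,\,y_\nu e_\nu).
\]
These two subspaces are orthogonal. Their Gram matrices are $D_j(1+y_\nu^2)$ and $D_j(A+e_\nu)$, which are invertible. The pairing of $c_1$ with $c_2$ is $D_j\big(A+(1+y_1y_2)e_1e_2\big)$, which vanishes by~\eqref{eq:guard}. Let $b_\nu$ be the orthogonal complement of $a_\nu+c_\nu$. It is nondegenerate of dimension $n$. It is orthogonal to $v$, because $v=c_\nu-a_\nu y_\nu e_\nu$ as block columns.
\end{proof}

\begin{prop}\label{prop:upper}
For all $N\ge2$ and all fields $\F$ we have $\lambda_\F(G_N)\le r+\mu/N$.
\end{prop}
\begin{proof}
A fitting matrix over the algebraic closure of $\F$ has its entries in an extension of some finite degree $d$. Replacing each entry by its $d\times d$ multiplication matrix over $\F$ multiplies both the block size and the rank by $d$. So we may assume that $\F$ is algebraically closed.

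Take an assignment $X_1,\dots,X_m$ of size $n$ as in (V2), and put $\delta=\lceil\rk X_1/N\rceil$. Choose matrices $0=T_0,T_1,\dots,T_N=X_1$ with $d_t:=\rk(T_t-T_{t-1})\le\delta$. We work in the space
\[
\Big(\bigoplus_{i\in\Phi}\F^n\Big)\oplus\F^\delta
\qquad\text{with the form}\qquad
\Big(\bigoplus_{i\in\Phi}D_i\Big)\oplus I .
\]
For the spare coordinate $l$ of a link $[i\to j;\,\dots]$ we set $D_l=D_j$. The other $D_i$ are invertible symmetric matrices that will be chosen generically. Each frame vertex receives its own summand. Every other vertex receives a subspace that vanishes in the coordinates outside its support. Only the vertices $\kappa_t$ will use the summand $\F^\delta$.

\emph{Points.} We list the blocks in the order in which the supports were given. Put
\[
o=(I,\dots,I),\qquad p=(I,X_1,\dots,X_m),\qquad z_h=(I,X_1,I,X_1).
\]
In (C3), both $q$ and $q'$ are $(I,I,I)$ on their supports. In (C4), put $q=(I,X_i,I,X_i)$.

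\emph{Links and adders.} For a link $[i\to j;\,\dots]$ we choose a matrix $Y$ as follows. If $i=0$, then $Y$ is the $j$-th block of the first listed point. For the last link in (C4), $Y$ is the left factor $X_i$ of the product. In all other cases $Y=I$. The link receives the subspace $(-D_i^{-1}Y\tr,\,D_j^{-1})$. Its pairing with a block column $s$ is $s_j-Ys_i$. An adder receives $(-D_i^{-1},-D_j^{-1},D_k^{-1})$. Its pairing with $s$ is $s_k-s_i-s_j$.

\emph{Ladders.} Let $\Pi_h$ be the sum of the summands $\sigma_h$ and $\tau_h$. For $0\le t\le N$, let $P_t=(I,T_t)\subseteq\Pi_h$. Then $P_0$ is the subspace of the vertex $\sigma_h$, and $P_N$ is the component of $z_h$ in $\Pi_h$. For $0<t<N$, the vertex $\pi_t$ receives $P_t$. The space $P_{t-1}+P_t$ has dimension $n+d_t$. The vertex $\kappa_t$ receives the orthogonal complement of this space in $\Pi_h$, together with the first $d_t$ unit vectors of $\F^\delta$. This has dimension $n$.

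\emph{Nondegeneracy.} We need the points, the links, the adders, and the spaces $P_t$ and $P_{t-1}+P_t$ to be nondegenerate. The spaces of the $\kappa_t$ are then nondegenerate as well. Each requirement says that a rational function of the $D_i$ does not vanish. Since $\F$ is infinite, it suffices to check that none of these functions is identically zero.

For a point, or for $P_t$, the Gram matrix is $D_0$, or $D_{\sigma_h}$, plus terms that do not involve this matrix. For a link or an adder the same holds with $D_j^{-1}$ or $D_k^{-1}$. For $P_{t-1}+P_t$, use the basis formed by $(I,T_t)$ and $(0,B)$, where $B$ is a basis matrix of $\im(T_t-T_{t-1})$. The part of the Gram determinant of highest degree in $D_{\sigma_h}$ is $\det D_{\sigma_h}\cdot\det(B\tr D_{\tau_h}B)$, which is not identically zero. So suitable $D_i$ exist.

\emph{Guards.} The $j$-th block of a link is invertible, so its subspace has the form $(X,I,0)$ in the coordinates $i,j,l$. Proposition~\ref{prop:guard} provides its guards.

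By these choices, all required orthogonality relations hold with at most one exception for each equation of $\Sigma$. The exception is the pair formed by $p$ and the link in (C2), the adder in (C3), or the last link in (C4). The pairing is then $X_k-I$, $X_k-X_i-X_j$, or $X_k-X_iX_j$, and it has rank $o(n)$. Form $M$ by~\eqref{eq:gram}, and replace the two blocks of each exceptional pair by zero. The resulting matrix fits $G_N$, and its rank is at most
\[
rn+\delta+o(n)\le(r+\mu/N)\,n+o(n).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:transfer}
If $\mu$ is the value of a system, then there are a graph $G$ and an integer $k$ such that $\lambda_\F(G)=k+\mu$ for every field $\F$.
\end{theorem}
\begin{proof}
By Observation~\ref{obs:elementary} we may assume that the system is elementary. Take $N\ge\max(2,N_0)$. Propositions~\ref{prop:lower} and~\ref{prop:upper} give $\lambda_\F(G_N)=r+\mu/N$ for every field. By Observation~\ref{obs:union}, the disjoint union of $N$ copies of $G_N$ has fractional minrank $Nr+\mu$.
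\end{proof}

\begin{theorem}\label{thm:main}
Let $\alpha$ be a real algebraic number, or the transcendental number $\xi$. There are a graph $G$ and an integer $k$ such that $\lambda_\F(G)=k+\alpha$ for every field $\F$.
\end{theorem}
\begin{proof}
For $\xi$, combine Proposition~\ref{prop:transcendental} with Theorem~\ref{thm:transfer}. If $\alpha$ is algebraic, we may add an integer to it and assume that $0<\alpha\le1$. Apply Proposition~\ref{prop:algebraic} and Theorem~\ref{thm:transfer} to $\alpha/2$, and take two disjoint copies of the resulting graph.
\end{proof}

Every ratio $\mr_n(G)/n$ is rational, so we also obtain the following.

\begin{corollary}
There is a graph for which the infimum in Definition~\ref{def:minrank} is not attained over any field.
\end{corollary}

\section{Network capacity and rank functions of subspaces}

A \emph{network} is a finite acyclic digraph in which some nodes hold messages and some nodes demand messages. In a linear $(n,\ell)$-solution over $\F$, the messages lie in $\F^n$ and each edge carries a vector in $\F^\ell$. This vector is a linear function of the messages and incoming vectors at the tail of the edge. Each demanded message must be a linear function of the data available at the demanding node. The \emph{linear coding capacity} over $\F$ is the supremum of $n/\ell$ over all such solutions~\cite{CDFZ06}. A network is \emph{multiple-unicast} if each message is held by one node and demanded by one node.

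\begin{corollary}\label{cor:network}
There is a multiple-unicast network whose linear coding capacity is the same transcendental number over every field.
\end{corollary}
\begin{proof}
Let $G$ satisfy $\lambda_\F(G)=k+\xi$ for all $\F$. We use the usual network of an index coding problem. For each vertex $v$ it has a node $s_v$ that holds $x_v$ and a node $t_v$ that demands $x_v$. There are two further nodes $a,a'$. The edges are $a\to a'$, all $s_v\to a$, all $a'\to t_v$, and $s_u\to t_v$ whenever $u$ and $v$ are adjacent in $G$.

In a linear $(n,\ell)$-solution, the vector on $a\to a'$ is a linear index code of length $\ell$. Conversely, a linear index code has $\ell\ge n$. It gives a solution in which the sources send their messages unchanged and $a'$ forwards the code. So the linear coding capacity is $1/(k+\xi)$.
\end{proof}

A family $(W_v)_{v\in V}$ of finite dimensional subspaces of a vector space has the \emph{rank function} $h(U)=\dim\sum_{v\in U}W_v$, for $U\subseteq V$. Let $\Gamma_V(\F)$ be the closed convex cone generated by all rank functions over $\F$.

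\begin{corollary}\label{cor:cone}
There is a finite set $V$ such that, for every field $\F$, the cone $\Gamma_V(\F)$ is not a finite Boolean combination of sets defined by polynomial inequalities with real algebraic coefficients.
\end{corollary}
\begin{proof}
Let $G$ be as in the previous proof, with vertex set $V$. Let $v^\perp$ be the set of vertices orthogonal to $v$, and put $\phi(h)=\min_v\big(h(v^\perp\cup\{v\})-h(v^\perp)\big)$.

The spans of the block columns of a fitting matrix $M$ have a rank function with $h(V)=\rk M$ and $\phi(h)\ge n$. Conversely, let $h$ be a rank function with $\phi(h)=n\ge1$. For each $v$, choose $n$ vectors of $W_v$ that are independent modulo $\sum_{u\in v^\perp}W_u$. Choose $n$ dual functionals that vanish on this sum. Evaluating all the functionals on all the vectors gives a fitting matrix of rank at most $h(V)$.

Rank functions are closed under addition, so their positive multiples are dense in $\Gamma_V(\F)$. By continuity,
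\[
\lambda_\F(G)=\inf\{\,h(V)/\phi(h)\mid h\in\Gamma_V(\F),\ \phi(h)>0\,\}.
\]
If the cone had a description as in the statement, this infimum would be algebraic by the Tarski--Seidenberg theorem. But it equals $k+\xi$.
\end{proof}

\section{Conclusions}

The fractional minrank of an undirected graph can have any algebraic fractional part, and it can be transcendental. Hence the fractional Haemers bound, the optimal rate of linear index coding, and the linear coding capacity of a network need not be rational. Theorem~\ref{thm:transfer} applies to every system that has a value, so it can be reused with other matrix equations.

Our lower bound relies on linearity throughout. It does not decide whether the broadcast rate of~\cite{AHLSW08}, or the coding capacity of a network, can be irrational when nonlinear codes are allowed. We have also made no attempt to keep the graphs small. It would be interesting to know the least number of vertices for which an irrational value occurs, and to describe the set of all values.

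\begin{thebibliography}{99}

\bibitem{AHLSW08} N.~Alon, A.~Hassidim, E.~Lubetzky, U.~Stav, and A.~Weinstein. Broadcasting with side information. In \emph{Proc.\ 49th IEEE Symposium on Foundations of Computer Science}, 2008.

\bibitem{Aus13} T.~Austin. Rational group ring elements with kernels having irrational dimension. \emph{Proc.\ London Math.\ Soc.}, 107, 2013.

\bibitem{BBJK11} Z.~Bar-Yossef, Y.~Birk, T.~S. Jayram, and T.~Kol. Index coding with side information. \emph{IEEE Trans.\ Inform.\ Theory}, 57, 2011.

\bibitem{Bla13} A.~Blasiak. \emph{A Graph-Theoretic Approach to Network Coding}. PhD thesis, Cornell University, 2013.

\bibitem{BC19} B.~Bukh and C.~Cox. On a fractional version of Haemers' bound. \emph{IEEE Trans.\ Inform.\ Theory}, 65, 2019.

\bibitem{CDFZ06} J.~Cannons, R.~Dougherty, C.~Freiling, and K.~Zeger. Network routing capacity. \emph{IEEE Trans.\ Inform.\ Theory}, 52, 2006.

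\bibitem{DFZ05} R.~Dougherty, C.~Freiling, and K.~Zeger. Insufficiency of linear coding in network information flow. \emph{IEEE Trans.\ Inform.\ Theory}, 51, 2005.

\bibitem{DFZ06} R.~Dougherty, C.~Freiling, and K.~Zeger. Unachievability of network coding capacity. \emph{IEEE Trans.\ Inform.\ Theory}, 52, 2006.

\bibitem{GS64} E.~S. Golod and I.~R. Shafarevich. On the class field tower. \emph{Izv.\ Akad.\ Nauk SSSR Ser.\ Mat.}, 28, 1964.

\bibitem{Gra14} \L.~Grabowski. On Turing dynamical systems and the Atiyah problem. \emph{Invent.\ Math.}, 198, 2014.

\bibitem{GW} B.~Grossmann and H.~J. Woerdeman. Fractional minimal rank. \emph{Linear and Multilinear Algebra}.

\bibitem{Hae81} W.~Haemers. An upper bound for the Shannon capacity of a graph. In \emph{Algebraic Methods in Graph Theory}, Colloq.\ Math.\ Soc.\ J\'anos Bolyai 25, 1981.

\bibitem{KS67} S.~Kochen and E.~P. Specker. The problem of hidden variables in quantum mechanics. \emph{J.\ Math.\ Mech.}, 17, 1967.

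\bibitem{KY22} L.~K\"uhne and G.~Yashfe. On entropic and almost multilinear representability of matroids. arXiv:2206.03465.

\bibitem{Li23} C.~T. Li. Undecidability of network coding, conditional information inequalities, and conditional independence implication. \emph{IEEE Trans.\ Inform.\ Theory}, 69, 2023.

\bibitem{Pee96} R.~Peeters. Orthogonal representations over finite fields and the chromatic number of graphs. \emph{Combinatorica}, 16, 1996.

\bibitem{Rid57} D.~Ridout. Rational approximations to algebraic numbers. \emph{Mathematika}, 4, 1957.

\bibitem{Sal63} R.~Salem. \emph{Algebraic Numbers and Fourier Analysis}. D.~C. Heath, 1963.

\bibitem{ZC05} A.~Zomorodian and G.~Carlsson. Computing persistent homology. \emph{Discrete Comput.\ Geom.}, 33, 2005.

\end{thebibliography}

\end{document}
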